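\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[3D viscous flow around a thin wire]{Three-dimensional incompressible viscous flow around a thin wire with arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier-Stokes equations with the no-slip condition outside a round wire of radius $\e$, whose axis is any smooth knot or link. The initial vorticity and the circulations around the wire are fixed, and may be arbitrarily large. We prove that the Leray-Hopf solution is unique and smooth on a time interval independent of $\e$. As $\e\to0$ it converges, with an explicit rate, to a flow in the whole space whose initial vorticity contains a vortex filament in place of the wire. Convergence lasts as long as the limit is regular, and for all time in the case of a ring with axisymmetric, swirl-free data. The proof rests on a capacity estimate for the Stokes semigroup and on an $L^2$ bound for the linearized flow which holds at every Reynolds number.
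\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with a viscous incompressible fluid in three dimensions which initially circulates around a very thin solid. Take disjoint smooth closed curves $\CC_1,\dots,\CC_N$, possibly knotted and linked, and thicken them into a wire of radius $\e$. Prescribe, independently of $\e$, the initial vorticity $\omega_0$ and the circulation $\gamma_j$ around each component. Let $u^\e$ be a Leray-Hopf solution of the Navier-Stokes equations with these data, vanishing on the wire. We will show, with no restriction on the size of the data, that $u^\e$ is unique and smooth on a time interval independent of $\e$. We will also show that $u^\e$ converges to a solution $u$ in $\R^3$ with initial vorticity
\[\omega_0+\sum_j\gamma_j\delta_{\CC_j},\]
where $\delta_{\CC_j}$ is the tangential line measure on $\CC_j$. At each positive time in the interval of regularity of $u$, the $L^2$ error is $O(|\log\e|^{-1/2})$. The precise statement is Theorem \ref{main}.

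The planar version of this question was posed by Iftimie, Lopes Filho and Nussenzveig Lopes. In an ideal fluid, the circulation around a shrinking obstacle leaves a point vortex fixed at its position \cite{ILN03}. In a viscous fluid it affects only the initial data of the limit. This was proved in \cite{ILN06} for circulations small compared with the viscosity, and that paper asks about large circulations and about other singularly perturbed domains. The long-time results of \cite{IKL,GM}, which are related to \cite{ILN06} by scaling, also require small circulation.

In three dimensions, Iftimie and Kelliher \cite{IK} treated obstacles shrinking to a point, and Lacave \cite{La} treated obstacles shrinking to a curve or a surface. Both works use initial velocities bounded in $L^2$, so no circulation survives in the limit. With fixed circulation, the energy grows like $|\log\e|$ and the velocity near the wire is of order $1/\e$. The energy inequality then gives no uniform bound, and the standard local theory guarantees smoothness only for times of order $\e^2$. Thin loops with circulation have been studied in ideal fluids by Glass, Meyer and Sueur \cite{GMS}. We know of no earlier result on the viscous problem, even for small circulation.

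The limit problem has its own history. Solutions starting from a vortex filament were constructed by Giga and Miyakawa \cite{GiM} for small circulation. For a circle and any circulation, axisymmetric solutions exist \cite{FS} and are unique \cite{GS}. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} proved local well-posedness for any smooth closed curve and any circulation; see also \cite{FV} for the motion of the filament. We do not use these theorems, but we take two ideas from \cite{BGH}: curvature is a subcritical perturbation, and a straight filament can be reduced to the planar case by a Fourier transform along its axis. Our planar estimate uses a cancellation due to Gallay and Wayne \cite{GW} and a splitting of the vorticity in the spirit of \cite{GG}.

The analysis in \cite{BGH} is carried out for the vorticity, which has no convenient boundary condition on a no-slip wall. We work with the velocity instead. The main point is that the flow linearized around the wire grows in $L^2$ at most like a small power of time, uniformly in $\e$ and however large the circulation is. This is enough, because an explicit approximate solution leaves an error of size $t^{3/10}$ in $L^2$, below the critical size $t^{1/4}$.

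Section 2 compares the Stokes semigroups with and without the wire. Section 3 formulates the problem, and Section 4 builds the approximate solution. The linearized flow is estimated in Sections 5 and 6, and the nonlinear problem is solved in Section 7. We pass to the limit in Section 8 and discuss what remains open in Section 9.

We end with some notation. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, $a\odot b=a\otimes b+b\otimes a$ and $y^\perp=(-y_2,y_1)$. Fields defined outside the wire are extended by zero. The viscosity $\nu$ is normalized to $1$ by replacing $u(t,x)$ with $\nu^{-1}u(t/\nu,x)$. Constants may depend on the curves, on the data and on a bound for the time interval, but never on $\e$. A constant depends on a parameter $\Lambda$ only if it is written $C_\Lambda$.

\section{Estimates for the Stokes semigroup}

Let $\CC=\bigcup_j\CC_j$, each curve being smooth, embedded and oriented, and set $r(x)=\operatorname{dist}(x,\CC)$. Fix $r_0\le1/2$ such that $\{r<3r_0\}$ is a tubular neighborhood of $\CC$. On an arc $c(\sigma)$ of $\CC$, parametrized by arclength, choose a positive orthonormal frame $(e_1,e_2,c')$ with $e_1'$ and $e_2'$ parallel to $c'$. In the coordinates
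\[x=c(\sigma)+y_1e_1(\sigma)+y_2e_2(\sigma)\]
we have $r=|y|$, and the Euclidean metric is
\[|dy|^2+h^2d\sigma^2,\qquad h=1-c''\cdot(y_1e_1+y_2e_2).\]
We may assume $1/2\le h\le2$. Let $\vartheta$ be the polar angle of $y$. Two such frames differ by a constant rotation, so $h$, $\nabla\sigma$ and $\nabla\vartheta$ do not depend on the chart.

For $0<\e\le r_0/2$ put $\Pi_\e=\{r>\e\}$, and put $\Pi_0=\R^3$. Let $H_\e$ and $V_\e$ be the closures, in $L^2$ and $H^1$, of the divergence-free fields in $C_c^\infty(\Pi_\e)$. Thus $H_\e\subset H_0$ and $V_\e\subset V_0$. Let $\PP_\e$ be the orthogonal projection of $L^2(\R^3)$ onto $H_\e$, let $\mathbb A_\e$ be the Stokes operator, and set $S_\e(t)=e^{-t\mathbb A_\e}\PP_\e$. The operator $S_\e(t)\dv$ is defined as minus the adjoint of $\nabla S_\e(t)$.

For $2\le p\le6$ write $\mu_p=\frac32(\frac12-\frac1p)$, so that $\mu_4=3/8$ and $\mu_5=9/20$. The spectral theorem and the Gagliardo-Nirenberg inequality in $\R^3$ give
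\begin{equation}\label{S}
\|S_\e(t)f\|_p\le Ct^{-\mu_p}\|f\|,\qquad \|S_\e(t)\dv F\|_p\le Ct^{-\frac12-\mu_p}\|F\|.
\end{equation}

To compare $S_\e$ with $S_0$ we use the classical logarithmic cutoff, applied to a vector potential.

\begin{lemma}\label{cut}
Let $0<2\e\le\lambda\le r_0$ and let $v\in H^2(\R^3)$ be divergence-free. There exists $v_\e\in V_\e$ such that
\[\lambda^{-1}\|v-v_\e\|+\|\nabla(v-v_\e)\|\le C\Big(\log\frac\lambda\e\Big)^{-1/2}N_\lambda(v),\]
where $N_\lambda(v)=\sum_{k=0}^2\lambda^{k-1}\|\nabla^kv\|_{L^2(r<\lambda)}$.
\end{lemma}

\begin{proof}
By density we may take $v$ smooth. Let $\bar x$ be the point of $\CC$ nearest to $x$, and let $\phi_\tau(x)=\bar x+\tau(x-\bar x)$. The flux $2$-form of $v$ is closed. Its pullback by $\phi_0$ vanishes, because $\CC$ is one-dimensional. Poincar\'e's homotopy formula therefore gives $v=\curl\Psi$ in $\{r<\lambda\}$, with
\[\Psi(x)=\int_0^1D\phi_\tau(x)^T\big[v(\phi_\tau(x))\times(x-\bar x)\big]\,d\tau.\]
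Set $m(\sigma)=\sup_{|y|<\lambda}|v(\sigma,y)|$ and $g(\sigma,y)=\int_0^1|\nabla v|(\sigma,\tau y)\,d\tau$. Then $|\Psi|\le Crm$ and $|\nabla\Psi|\le C(m+rg)$.

Let $L=\log(\lambda/\e)$ and $\eta=\eta_0(L^{-1}\log(\lambda/r))$. Here $\eta_0:\R\to[0,1]$ is smooth, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Then $v_\e=v-\curl(\eta\Psi)$ belongs to $V_\e$. We have $v-v_\e=\eta v+\nabla\eta\times\Psi$ and $|\nabla^k\eta|\le CL^{-1}r^{-k}$ for $k=1,2$. Hence, in $\{r<\lambda\}$,
\[|v-v_\e|\le\eta m+\frac{Cm}L,\qquad |\nabla(v-v_\e)|\le\eta|\nabla v|+\frac{Cm}{Lr}\mathbf 1_{r>\e}+\frac{Cg}L.\]

On a cross-section $D=\{|y|<\lambda\}$, the bound $\eta\le CL^{-1}\log(\lambda/r)$ gives $\|\eta\|_{L^4(D)}\le C\lambda^{1/2}/L$. Minkowski's inequality gives $\|g\|_{L^4(D)}\le2\|\nabla v\|_{L^4(D)}$, and Sobolev's inequality gives
\[m+\lambda^{1/2}\|\nabla v\|_{L^4(D)}\le C\sum_{k=0}^2\lambda^{k-1}\|\nabla^kv\|_{L^2(D)}.\]
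Since $\|r^{-1}\mathbf 1_{r>\e}\|_{L^2(D)}=\sqrt{2\pi L}$, the claimed inequality holds on each cross-section. It remains to square it and integrate in $\sigma$.
\end{proof}

For $\e>0$ define
\[D_\e(t)=S_\e(t)-S_0(t),\qquad \kappa_\e(t)=\big(\log(e+t/\e^2)\big)^{-1/2},\qquad \ell_\e=|\log\e|^{-1/2}.\]
We will use two elementary inequalities:
\begin{equation}\label{kap}
\kappa_\e(t)\le C\ell_\e t^{-1/20}\quad(t\le T),\qquad
\kappa_\e(t)\le C_\Lambda\kappa_\e(s)(s/t)^{1/4}\quad(t\le\Lambda s).
\end{equation}
For the first, distinguish $t\le\e$ from $t\ge\e$. For the second, note that $\kappa_\e(t)^2\le\kappa_\e(s)^2(1+\log(s/t))$ when $t\le s$.

\begin{proposition}\label{D}
Let $0<t\le T$ and $2\le p\le6$. Then:
\begin{enumerate}
\item[(D1)] $\|D_\e(t)f\|_p\le C\kappa_\e(t)\,t^{-\mu_p}\|f\|$;
\item[(D2)] $\|D_\e(t)\dv F\|_p\le C\kappa_\e(t)\,t^{-\frac12-\mu_p}\|F\|$;
\item[(D3)] $\|D_\e(t)f\|_p\le C\kappa_\e(t)\,t^{\frac9{20}-\mu_p}\|f\|_{H^{9/10}}$, provided $t\ge4\e^2$.
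\end{enumerate}
\end{proposition}

\begin{proof}
We claim that, for $b\in\{0,9/10\}$ and $4\e^2\le t\le T$,
\begin{equation}\label{Db}
\|D_\e(t)f\|+\sqrt t\,\|\nabla D_\e(t)f\|\le C\kappa_\e(t)\,t^{b/2}\|f\|_{H^b}.
\end{equation}
For $b=0$ this is also true when $t<4\e^2$, since $\kappa_\e(t)$ is then bounded below.

Put $\lambda=\min(\sqrt t,r_0)$, which is comparable to $\sqrt t$. Write
\[D_\e(t)f=\frac1{2\pi i}\int e^{\zeta t}\big(R_\e(\zeta)-R_0(\zeta)\big)f\,d\zeta,\qquad R_\e(\zeta)=(\zeta+\mathbb A_\e)^{-1}\PP_\e,\]
where the contour is the boundary of $\{|\zeta|>1/t,\ |\arg\zeta|<3\pi/4\}$.

On this contour, $v=R_0(\zeta)f$ satisfies $\|\nabla^kv\|_{H^b}\le Ct^{1-k/2}\|f\|_{H^b}$ for $k\le2$. In tubular coordinates we have $H^b\subset L^2_\sigma L^{2/(1-b)}_y$, so H\"older's inequality gives $\|\varphi\|_{L^2(r<\lambda)}\le C\lambda^b\|\varphi\|_{H^b}$. Hence $N_\lambda(v)\le Ct^{(1+b)/2}\|f\|_{H^b}$.

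Next, $R_\e(\zeta)f$ is the Galerkin approximation of $v$ in $V_\e\subset V_0$ for the form $\zeta\langle\cdot,\cdot\rangle+\langle\nabla\cdot,\nabla\cdot\rangle$. On the diagonal, the modulus of this form is comparable to $\|w\|_\zeta^2=|\zeta|\|w\|^2+\|\nabla w\|^2$. C\'ea's lemma and Lemma \ref{cut} yield
\[\|R_\e(\zeta)f-v\|_\zeta\le C\|v_\e-v\|_\zeta\le C(|\zeta|t)^{1/2}\kappa_\e(t)\,t^{(1+b)/2}\|f\|_{H^b}.\]
Integration along the contour proves \eqref{Db}.

Estimates (D1) and (D3) follow by the Gagliardo-Nirenberg inequality, and (D2) with $p=2$ follows by duality. For the other values of $p$, use the identity
\[D_\e(2t)\dv=D_\e(t)S_\e(t)\dv+S_0(t)D_\e(t)\dv.\qedhere\]
\end{proof}

For times shorter than $\e^2$ we use results of Farwig, Kozono and Sohr \cite{FKS1,FKS2}. On a domain of uniform $C^2$ type, and for $2\le q<\infty$, the Leray projector is bounded on $L^2\cap L^q$, and so is the Stokes semigroup on any bounded time interval. The bounds depend only on $q$, on the interval and on the constants defining the type. The domains $\e^{-1}\Pi_\e$ are all of one type. Taking $q=5$ and rescaling, we obtain
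\begin{equation}\label{FKS}
\|S_\e(t)f\|_5\le C\big(\|f\|_5+\e^{-9/10}\|f\|\big),\qquad 0<t\le4\e^2.
\end{equation}

\begin{proposition}\label{L5}
Fix a divergence-free $a\in H^{9/10}(\R^3)$. For $0<t\le1$,
\[\|S_\e(t)a\|_5\le C,\qquad \|D_\e(t)a\|_5\le C\kappa_\e(t),\qquad\|D_\e(t)a\|\le C\ell_\e.\]
\end{proposition}

\begin{proof}
Recall that $H^{9/10}\subset L^5$ and that $\|S_0(t)a-a\|\le Ct^{9/20}$. For $t\ge4\e^2$ the claims follow from (D3) and \eqref{kap}.

For $t<4\e^2$, put $\tilde a=a-S_\e(4\e^2)a$. By (D3), $\|\tilde a\|_5\le C$ and $\|\tilde a\|\le C\e^{9/10}$. Now
\[S_\e(t)a=S_\e(t+4\e^2)a+S_\e(t)\tilde a.\]
Together with (D3) and \eqref{FKS}, this gives $\|S_\e(t)a\|_5\le C$ and $\|S_\e(t)a-a\|\le C\e^{9/10}$. The claims follow.
\end{proof}

\section{The vanishing wire}

Let $\langle\delta_{\CC_j},\varphi\rangle=\oint_{\CC_j}\varphi\cdot dx$, and let $B_j=\curl(-\Delta)^{-1}\delta_{\CC_j}$ be the Biot-Savart field of $\CC_j$. Fix real numbers $\gamma_j$ and a divergence-free field $v_0\in H^1(\R^3)$, with vorticity $\omega_0=\curl v_0$. Define
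\begin{equation}\label{data}
u_0=v_0+\sum_j\gamma_jB_j,\qquad u_0^\e=\PP_\e(u_0\mathbf 1_{\Pi_\e}).
\end{equation}
Thus $u_0^\e$ is the square-integrable, divergence-free field, tangent to the wire, which differs from $u_0$ by a gradient in $\Pi_\e$. It has the same vorticity as $u_0$ in $\Pi_\e$, and the same circulations. If $\omega_0$ vanishes near $\CC$, the circulation around the $j$-th component is $\gamma_j$ for all small $\e$.

We study the problem
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_tu^\e+\dv(u^\e\otimes u^\e)-\Delta u^\e=-\nabla p^\e,\quad\dv u^\e=0&\mbox{in }(0,\infty)\times\Pi_\e,\\
u^\e=0&\mbox{on }(0,\infty)\times\partial\Pi_\e,\\
u^\e(0,\cdot)=u_0^\e&\mbox{in }\Pi_\e.
\end{array}\right.
\end{equation}
A Leray-Hopf solution is a weak solution in $L^\infty_tH_\e\cap L^2_{t,\rm loc}V_\e$ which satisfies the energy inequality from time $0$. Such solutions always exist. We recall Serrin's theorem, see \cite[Chapter V, Section 1]{So}. If a weak solution in this energy class belongs to $L^8(0,T;L^4)$, then it satisfies the energy equality, it is smooth up to the boundary for positive times, and every Leray-Hopf solution with the same data equals it on $[0,T]$.

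We now isolate the singular part of the data. From here on, $\gamma$ stands for $\gamma_j$ near $\CC_j$. Let $\chi=\chi(r)$ be a smooth cutoff, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. Set
\[U_0=\frac{\gamma\chi}{2\pi r}\,\nabla\sigma\times\nabla r=\frac{\gamma\chi}{2\pi h}\,\nabla\vartheta.\]
Any field of the form $g(r)\nabla\sigma\times\nabla r$ is divergence-free and tangent to the surfaces $r=\mathrm{const}$.

\begin{lemma}\label{init}
The field $a_0=u_0-U_0$ is divergence-free and belongs to $H^{9/10}(\R^3)$. Moreover, $u_0^\e=U_0\mathbf 1_{\Pi_\e}+\PP_\e a_0$.
\end{lemma}

\begin{proof}
The function $\chi/h$ is smooth and equals $1$ on $\CC$. Therefore
\[\curl U_0=\sum_j\gamma_j\delta_{\CC_j}+\rho,\qquad\rho=\frac\gamma{2\pi}\nabla(\chi/h)\times\nabla\vartheta.\]
The field $\rho$ has compact support and is $O(1/r)$, so $\rho\in L^1\cap L^{15/8}\subset H^{-1/10}$. The difference $a_0-v_0$ is the Biot-Savart field of $-\rho$, and its Fourier transform is bounded by $|\hat\rho(k)|/|k|$. Hence it belongs to $H^{9/10}$. The last assertion holds because $U_0\mathbf 1_{\Pi_\e}\in H_\e$.
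\end{proof}

\section{The stopped cylinder and an approximate solution}

In each cross-section, the flow should resemble the planar flow outside a rotating disk which is suddenly brought to rest; compare \cite[Section 5]{ILN06}. That flow is
\[W^\e(t,y)=\frac{\gamma y^\perp}{2\pi|y|^2}\,G^\e(t,|y|),\]
where $G^\e$ is the bounded solution of
\[\partial_tG=\partial_r^2G-r^{-1}\partial_rG\quad(r>\e),\qquad G(t,\e)=0,\qquad G(0,r)=1.\]
Outside the disk, $W^\e$ solves the heat equation with Dirichlet condition. For $\e=0$ we take $G^0=1-e^{-r^2/4t}$, so that $W^0$ is the Lamb-Oseen vortex.

\begin{lemma}\label{W}
We have $|W^\e|\le|W^0|\le C(r+\sqrt t)^{-1}$ and $|W^\e-W^0|\le C\e/t$.
\end{lemma}

\begin{proof}
For $r>\e$, the function $G^0(t,r-\e)$ is a subsolution, because $\partial_rG^0\ge0$ and $1/r<1/(r-\e)$. The maximum principle gives
\[G^0(t,r-\e)\le G^\e(t,r)\le G^0(t,r).\]
Since $\partial_rG^0\le r/2t$, it follows that $0\le G^0-G^\e\le\e r/2t$. The same bound holds for $r\le\e$, where $G^\e=0$. Finally, $G^0\le\min(1,r^2/4t)$.
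\end{proof}

We place this flow along the wire by setting
\[U^\e=\frac{\gamma\chi G^\e}{2\pi r}\,\nabla\sigma\times\nabla r=\frac\chi h\,(W^\e_1e_1+W^\e_2e_2),\qquad\e\ge0.\]
This field is divergence-free, vanishes on the wire for $t>0$, and has initial value $U_0\mathbf 1_{\Pi_\e}$. For each $\e>0$ it is bounded and belongs to $C([0,1];H_\e)\cap L^2(0,1;V_\e)$. By Lemma \ref{W}, for $0<t\le1$,
\begin{equation}\label{U}
|U^\e|\le\frac K{r+\sqrt t},\qquad|U^\e-U^0|\le\frac{C\e}t,\qquad|U^\e-U^0|\le\frac{C(\e/t)^{1/20}}{r+\sqrt t}.
\end{equation}
The third inequality follows from the first two, since $r+\sqrt t$ is bounded on the support.

\begin{lemma}\label{res}
For $\e\ge0$ and $0<t\le1$ we have, in $\Pi_\e$,
\[\partial_tU^\e+\dv(U^\e\otimes U^\e)-\Delta U^\e+\nabla P^\e=\dv E^\e+f^\e,\]
where
\[\|E^\e\|+\sqrt t\,\|f^\e\|\le Ct^{-1/5},\qquad\|E^\e-E^0\|+\sqrt t\,\|f^\e-f^0\|\le C\e^{1/20}t^{-1/4}.\]
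\end{lemma}

\begin{proof}
We omit the index $\e$, and identify a planar vector $W$ with $W_1e_1+W_2e_2$. In our coordinates,
\[\Delta=\Delta_y+h^{-1}\nabla_yh\cdot\nabla_y+h^{-1}\partial_\sigma h^{-1}\partial_\sigma.\]
The components $W_i$ do not depend on $\sigma$ and satisfy $\partial_tW_i=\Delta_yW_i$. Hence $\partial_tU-\Delta U$ is a linear expression in $W$ and $\nabla_yW$, with smooth coefficients independent of $\e$. Using $\partial_{y_i}=e_i\cdot\nabla$ and a partition of unity along $\CC$, we write it as the divergence of a term linear in $W$, plus another term linear in $W$.

Next, $W\cdot\nabla_y\chi=0$ and $W\cdot\nabla_yW=-|W|^2y/r^2$. Choose the radial function $P$ with $\partial_rP=\chi^2|W|^2/r$. Then
\[U\cdot\nabla U+\nabla P=\chi^2(1-h^{-2})\frac y{r^2}|W|^2+\frac{\chi^2}h(W\cdot\nabla_yh^{-1})\,W.\]
Since $h-1=O(r)$, this is quadratic in $W$ with bounded coefficients.

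Thus $E$ is linear in $W$, and $f$ is the sum of a linear and a quadratic term. All coefficients are bounded, independent of $\e$ and supported in $\{r\le2r_0\}$. On that set, $(r+\sqrt t)^{-1}$ has $L^2$ norm at most $C(\log(e/t))^{1/2}\le Ct^{-1/5}$, and its square has $L^2$ norm at most $Ct^{-1/2}$. Both estimates now follow from Lemma \ref{W}, as in \eqref{U}.
\end{proof}

\section{Linearization at the Lamb-Oseen vortex}

We begin with the energy estimates for the linear problem
\begin{equation}\label{lin}
\partial_tw+\mathbb Aw+\PP\dv(U\odot w+F)=\PP f,\qquad|U|\le K/\sqrt t,
\end{equation}
posed in $\Pi_\e$ or in $\R^2$. It is well posed in the energy class from any initial time $s>0$. When $F=0$ and $f=0$,
\begin{equation}\label{en1}
\frac d{dt}\|w\|^2+\|\nabla w\|^2\le4\big\||U||w|\big\|^2.
\end{equation}
In general, for $\Lambda>1$, Gronwall's lemma gives
\begin{equation}\label{en2}
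\sup_{[s,\Lambda s]}\|w\|^2+\int_s^{\Lambda s}\|\nabla w\|^2dt\le C_\Lambda\Big(\|w(s)\|^2+\int_s^{\Lambda s}\big(\|F\|^2+s\|f\|^2\big)dt\Big).
\end{equation}
Inequality \eqref{en1} allows growth like $(t/s)^{2K^2}$, which is too fast when the circulation is large. In this section and the next we reduce the exponent.

Write $O=W^0$, and let $\Gamma=(4\pi t)^{-1}e^{-|y|^2/4t}$, so that $\curl O=\gamma\Gamma$.

\begin{lemma}\label{plane}
Let $v$ solve \eqref{lin} in $\R^2$ with $U=O$, $F=0$ and $f=0$. For every $\gamma\in\R$ and $0<s\le t$,
\[\|v(t)\|\le C(1+\gamma^2)\big(1+\log(t/s)\big)^{3/2}\|v(s)\|.\]
\end{lemma}

\begin{proof}
We may assume $v(s)\in C_c^\infty$. Split $\curl v=\omega_1+\omega_2$, where
\begin{align*}
\partial_t\omega_1+O\cdot\nabla\omega_1-\Delta\omega_1&=0,&\omega_1(s)&=\curl v(s),\\
\partial_t\omega_2+O\cdot\nabla\omega_2-\Delta\omega_2&=-\gamma\,v\cdot\nabla\Gamma,&\omega_2(s)&=0.
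\end{align*}
Both parts decay rapidly and have mean zero. Let $v_1$ and $v_2$ be the corresponding velocities.

We estimate $v_1$ by duality. Let $\varphi$ solve $\partial_\tau\varphi+O\cdot\nabla\varphi+\Delta\varphi=0$ for $s\le\tau\le t$, with $\varphi(t)\in C_c^\infty$. By rotational symmetry, $\partial_\vartheta\varphi$ solves the same equation. The function $k=r^{-1}\partial_\vartheta\varphi$ has mean zero on circles, and $k$ and $\partial_rk$ are bounded. It satisfies
\[\partial_\tau k+O\cdot\nabla k+\Delta k+\frac2r\,\partial_rk+\frac k{r^2}=0.\]
Multiply by $k$, integrate outside a small disk, and let the radius of the disk tend to zero. We obtain
\[\frac12\frac d{d\tau}\|k\|^2=\int\Big(|\partial_rk|^2+\frac{|\partial_\vartheta k|^2-k^2}{r^2}\Big)dy+\int_0^{2\pi}k(\tau,0^+,\vartheta)^2\,d\vartheta,\]
which is nonnegative by Wirtinger's inequality on circles. Hence $\|k(\tau)\|\le\|k(t)\|\le\|\nabla\varphi(t)\|$. Since $|O\cdot\nabla\varphi|=|O||k|$,
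\[\frac12\frac d{d\tau}\|\nabla\varphi\|^2=\|\Delta\varphi\|^2+\int\Delta\varphi\;O\cdot\nabla\varphi\,dy\ge-\frac{C\gamma^2}\tau\|\nabla\varphi(t)\|^2.\]
The integral $\int\omega_1\varphi\,dy$ is constant in time, and $\|v_1\|=\|\omega_1\|_{\dot H^{-1}}$. We conclude that
\begin{equation}\label{v1}
\|v_1(t)\|\le\big(1+C\gamma^2\log(t/s)\big)^{1/2}\|v(s)\|.
\end{equation}

For $\omega_2$ we use the Gaussian norm of \cite{GW}, $M^2=\int\omega_2^2\,\Gamma^{-1}dy$. The equation for $\omega_2$ can be solved in this weighted space, because its source belongs to it and $O$ is tangent to circles. Using $\partial_t\Gamma=\Delta\Gamma$ and $\nabla\Gamma=-y\Gamma/2t$, we find
\[\frac d{dt}M^2=-2\int\Gamma\,|\nabla(\omega_2/\Gamma)|^2dy+\frac\gamma t\int\omega_2\;y\cdot(v_1+v_2)\,dy.\]
The term containing $v_2$ vanishes, since the kernel $y\cdot(y-y')^\perp/|y-y'|^2$ is antisymmetric in $(y,y')$. As $|y|\Gamma^{1/2}\le C$, it follows that $M'\le C|\gamma|\,\|v_1\|/t$.

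Finally, $\|v_2\|\le CM$. Indeed, both sides are scale invariant, and at $t=1$ we have $\|\omega_2\|+\int|y||\omega_2|\,dy\le CM$ with $\omega_2$ of mean zero. Integrating the inequality for $M'$ and using \eqref{v1} finishes the proof.
\end{proof}

We next allow three-dimensional perturbations of the straight vortex $\OO(t,x)=(O(t,x_1,x_2),0)$.

\begin{lemma}\label{straight}
Let $w$ solve \eqref{lin} in $\R^3$ with $U=\OO$, $F=0$ and $f=0$. For every $\alpha>0$ there is $C=C(\alpha,\gamma)$ such that $\|w(t)\|\le C(t/s)^\alpha\|w(s)\|$ for $0<s\le t$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $x_3$, with frequency $\xi$. It suffices to prove the bound in $L^2(\R^2)$, uniformly in $\xi$. Write $w=(w',w_3)$. With all derivatives taken in $\R^2$, the system is
\begin{align*}
\partial_tw'+\dv(O\odot w')-\Delta w'+\nabla p&=-i\xi w_3O-\xi^2w',\\
\partial_tw_3+O\cdot\nabla w_3-\Delta w_3&=-i\xi p-\xi^2w_3,\\
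\dv w'&=-i\xi w_3.
\end{align*}
The pressure is given by Riesz transforms of $\OO\odot w$, so $\|p\|\le Ct^{-1/2}\|w\|$.

Suppose first that $s=1$, $\|w(1)\|=1$, $|\xi|\le1$ and $1\le t\le\Lambda$. By \eqref{en1}, $\|w\|\le C_\Lambda$. The second equation then gives $\|w_3\|\le1+C_\Lambda|\xi|$.

Let $w'=v+q$ be the planar Helmholtz decomposition, with $q$ a gradient. We have $\|\nabla q\|=|\xi|\|w_3\|$, so Ladyzhenskaya's inequality gives
\[\big\||O||q|\big\|\le\|O\|_4\|q\|_4\le C_\Lambda|\xi|^{1/2}.\]
Thus $v$ solves the planar problem \eqref{lin} with forces of size $C_\Lambda|\xi|^{1/2}$. By Lemma \ref{plane} and \eqref{en2},
\[\|v(t)\|\le C(1+\log t)^{3/2}+C_\Lambda|\xi|^{1/2}.\]
These bounds control $\||O||w|\|$. Inserting them in \eqref{en1}, we get
\[\|w(\Lambda)\|^2\le C(1+\log\Lambda)^4+C_\Lambda|\xi|.\]
Choose $\Lambda$ large, and then $\xi_0>0$ small, so that the right side is at most $\Lambda^{2\alpha}$ for $|\xi|\le\xi_0$.

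By scaling, $\|w(\Lambda s)\|\le\Lambda^\alpha\|w(s)\|$ whenever $s\xi^2\le\xi_0^2$. Iteration proves the claim for times up to $\xi_0^2/\xi^2$. For later times, \eqref{en1} gives
\[\frac d{dt}\|w\|^2\le\Big(\frac{4K^2}t-\xi^2\Big)\|w\|^2.\]
The coefficient is positive only for $t<4K^2/\xi^2$. The additional growth is therefore bounded in terms of $K$ and $\xi_0$.
\end{proof}

\section{Linearization around the wire}

Let $\Sigma_\e(t,s):H_\e\to H_\e$ be the solution operator of \eqref{lin} in $\Pi_\e$, with $U=U^\e$, $F=0$ and $f=0$.

\begin{proposition}\label{key}
There exist $T_1\in(0,1]$ and $C$ such that
\[\|\Sigma_\e(t,s)\|\le C(t/s)^{1/8}\qquad\mbox{for }0<s\le t\le T_1\mbox{ and }0\le\e\le r_0/2.\]
\end{proposition}

\begin{proof}
Fix $\Lambda\ge2$ and let $s\le1/\Lambda$ be small. We estimate $\Sigma_\e(\Lambda s,s)$, accounting first for the curvature and then for the boundary.

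\emph{Step 1: $\e=0$.} Rescale lengths by $\sqrt s$. The background becomes $U(t,x)=\sqrt s\,U^0(st,\sqrt s\,x)$, with $1\le t\le\Lambda$. Put $R=s^{-1/6}$. For each $a\in\R^3$ there is a field $\OO_a$, either zero or a rigid motion of a straight vortex with one of the circulations $\gamma_j$, such that
\begin{equation}\label{loc}
|U-\OO_a|\le C/R\quad\mbox{on }[1,\Lambda]\times B(a,R).
\end{equation}
Indeed, if $a$ is at distance at least $2R$ from the rescaled curve, take $\OO_a=0$ and use \eqref{U}. Otherwise, take the vortex along the tangent line at the nearest point of the curve. On $B(a,R)$, the rescaled coordinates $y$, the frame and the factor $h$ differ from their straight counterparts by at most $CR^2\sqrt s=C/R$. Moreover, $O$ is bounded and Lipschitz, uniformly for $t\ge1$. This proves \eqref{loc}.

Let $w$ be a solution with $\|w(1)\|=1$, and let $p$ be its pressure. By \eqref{en2} and the boundedness of the Riesz transforms,
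\[\sup_{[1,\Lambda]}\big(\|w\|^2+\|p\|^2\big)+\int_1^\Lambda\|\nabla w\|^2dt\le C_\Lambda.\]
Take $\psi\in C_c^\infty(B(0,1))$ with $\|\psi\|=1$, and set $\psi_a(x)=R^{-3/2}\psi((x-a)/R)$. For every $x$,
\[\int\psi_a^2\,da=1,\qquad\int\big(|\nabla\psi_a|^2+|\Delta\psi_a|^2\big)da\le CR^{-2}.\]
Put $w_a=\psi_aw$, $v_a=\PP_0w_a$ and $q_a=w_a-v_a$. Then $v_a$ solves \eqref{lin} with background $\OO_a$ and forces
\begin{align*}
F_a&=(U-\OO_a)\odot w_a+\OO_a\odot q_a,\\
f_a&=p\nabla\psi_a+(U\odot w)\nabla\psi_a-2\nabla\psi_a\cdot\nabla w-w\Delta\psi_a.
\end{align*}

We have $\|q_a\|\le\|w_a\|$ and $\|\nabla q_a\|=\|w\cdot\nabla\psi_a\|$. Ladyzhenskaya's inequality on the planes normal to the axis of $\OO_a$ gives
\[\big\||\OO_a||q_a|\big\|^2\le C\|q_a\|\|\nabla q_a\|\le C\|w_a\|\,\|w\cdot\nabla\psi_a\|.\]
The integral of the last expression in $a$ is at most $C_\Lambda/R$. Together with \eqref{loc}, this yields
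\[\int\!\!\int_1^\Lambda\big(\|F_a\|^2+\|f_a\|^2\big)dt\,da\le C_\Lambda/R.\]
Lemma \ref{straight} with $\alpha=1/16$, combined with \eqref{en2}, now gives
\[\int\|v_a(t)\|^2da\le Ct^{1/8}+C_\Lambda/R.\]
Since $|U||w_a|\le|\OO_a||v_a|+|\OO_a||q_a|+|U-\OO_a||w_a|$, we obtain
\[\big\||U||w(t)|\big\|^2=\int\big\||U||w_a(t)|\big\|^2da\le Ct^{-7/8}+C_\Lambda/R.\]
Integrating \eqref{en1} and undoing the scaling, we arrive at
\begin{equation}\label{step1}
\|\Sigma_0(\Lambda s,s)\|\le C\Lambda^{1/16}+C_\Lambda s^{1/12}.
\end{equation}

\emph{Step 2: $\e>0$ and $s\ge\e^2$.} Let $g\in H_\e$ with $\|g\|=1$. Put $w(t)=\Sigma_\e(t,s)g$ and $d(t)=w(t)-\Sigma_0(t,s)g$. Duhamel's formula gives
\begin{align*}
d(t)={}&D_\e(t-s)g-\int_s^tD_\e(t-\tau)\dv(U^\e\odot w)\,d\tau\\
&-\int_s^tS_0(t-\tau)\dv\big((U^\e-U^0)\odot w+U^0\odot d\big)\,d\tau.
\end{align*}
For $t\le\Lambda s$ we have $\|w\|\le C_\Lambda$. Also $\e/\sqrt s\le C\kappa_\e(s)$. By (D1), (D2), \eqref{kap} and \eqref{U},
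\[\|d(t)\|\le C_\Lambda\kappa_\e(s)\Big(\frac s{t-s}\Big)^{1/4}+\frac C{\sqrt s}\int_s^t\frac{\|d(\tau)\|}{\sqrt{t-\tau}}\,d\tau.\]
After rescaling time by $s$, Gronwall's lemma for weakly singular kernels yields $\|d(\Lambda s)\|\le C_\Lambda\kappa_\e(s)$. Hence, by \eqref{step1},
\[\|\Sigma_\e(\Lambda s,s)\|\le C\Lambda^{1/16}+C_\Lambda\big(s^{1/12}+\kappa_\e(s)\big).\]

\emph{Step 3: iteration.} Choose $\Lambda$ so that $C\Lambda^{1/16}+1\le\Lambda^{1/8}$. Then choose $T_1$ small and $M$ large so that
\[\|\Sigma_\e(\Lambda s,s)\|\le\Lambda^{1/8}\qquad\mbox{for }M\e^2\le s\le T_1.\]
Iterating, and using \eqref{en2} for a last incomplete step, we get the claim for $s\ge M\e^2$. On the interval $(0,M\e^2]$ we have $|U^\e|\le K/\e$, so \eqref{en1} bounds the growth there by $e^{2K^2M}$.
\end{proof}

\section{The nonlinear evolution}

We look for a solution of the form $u^\e=U^\e+z^\e$, including the case $\e=0$. Introduce
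\[\J_\e(F,f)(t)=\int_0^tS_\e(t-\tau)\big(\dv F+f\big)(\tau)\,d\tau,\qquad Q^\e(z)=U^\e\odot z+z\otimes z+E^\e.\]
By Lemmas \ref{init} and \ref{res}, the equation to be solved is
\begin{equation}\label{z}
z^\e=S_\e(\cdot)a_0-\J_\e\big(Q^\e(z^\e),f^\e\big).
\end{equation}

For $T\le T_1$ and $\beta\in\{1/5,1/4\}$, let $X_\beta$ be the Banach space of fields on $(0,T)\times\R^3$ with norm
\[\|z\|_{X_\beta}=\sup_{0<t<T}t^\beta\Big(\Big\|\frac{z(t)}{r+\sqrt t}\Big\|+t^{-1/8}\|z(t)\|_4\Big).\]
For the forces we use
\[[F,f]_\beta=\sup_{0<t<T}t^\beta\big(\|F(t)\|+\sqrt t\,\|f(t)\|\big).\]
All constants in this section are independent of $T$. By \eqref{U} and H\"older's inequality,
\begin{equation}\label{prod}
[U^\e\odot z,0]_\beta\le C\|z\|_{X_\beta},\qquad[z\otimes\tilde z,0]_\beta\le T^{1/20}\|z\|_{X_\beta}\|\tilde z\|_{X_{1/5}}.
\end{equation}

\begin{lemma}\label{J}
The following estimates hold:
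\begin{enumerate}
\item $\|\J_\e(F,f)\|_{X_\beta}+\sup_tt^{\beta-1/2}\|\J_\e(F,f)\|\le C[F,f]_\beta$;
\item $\|(\J_\e-\J_0)(F,f)\|_{X_{1/4}}+\sup_tt^{-1/4}\|(\J_\e-\J_0)(F,f)\|\le C\ell_\e[F,f]_{1/5}$;
\item $\|S_\e(\cdot)a_0\|_{X_{1/5}}\le C$ and $\|D_\e(\cdot)a_0\|_{X_{1/4}}\le C\ell_\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $[F,f]_\beta=1$. By \eqref{S}, for $p=2,4$,
\[\|\J_\e(F,f)(t)\|_p\le C\int_0^t(t-\tau)^{-\mu_p}\big((t-\tau)^{-\frac12}+\tau^{-\frac12}\big)\tau^{-\beta}d\tau\le Ct^{\frac12-\mu_p-\beta}.\]
This gives (1), since $(r+\sqrt t)^{-1}\le t^{-1/2}$.

For (2), repeat the computation with $\beta=1/5$, using (D1), (D2) and \eqref{kap}. The integrand gains the factor $\ell_\e(t-\tau)^{-1/20}$. It remains integrable because $7/8+1/20<1$.

For (3), note that $(r+\sqrt t)^{-1}$ has norm at most $Ct^{-1/5}$ in $L^{10/3}(\R^3)$. Therefore
\[\Big\|\frac z{r+\sqrt t}\Big\|+t^{-1/8}\|z\|_4\le Ct^{-1/5}\big(\|z\|+\|z\|_5\big).\]
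It remains to apply Proposition \ref{L5} and \eqref{kap}.
\end{proof}

The term $U^\e\odot z$ is not small. We invert it by means of Proposition \ref{key}.

\begin{lemma}\label{inv}
The operator $\mathcal L_\e z=z+\J_\e(U^\e\odot z,0)$ is invertible on $X_\beta$. The norm of its inverse is bounded independently of $\e\ge0$ and $T\le T_1$.
\end{lemma}

\begin{proof}
Let $\|g\|_{X_\beta}=1$ and $F=U^\e\odot g$, so that $\|F(t)\|\le Ct^{-\beta}$. Put $t_k=2^{-k}T$. Let $w_k$ vanish for $t\le t_{k+1}$ and solve \eqref{lin} with $U=U^\e$, $f=0$, and with $F$ replaced by $F\mathbf 1_{(t_{k+1},t_k)}$. By \eqref{en2} and Proposition \ref{key},
\[\|w_k(t)\|\le Ct_k^{1/2-\beta}(t/t_k)^{1/8}\qquad\mbox{for }t\ge t_{k+1}.\]
Since $1/2-\beta>1/8$, we have $\sum_k\|w_k(t)\|\le Ct^{1/2-\beta}$. The sum $w=\sum_kw_k$ therefore satisfies
\[w=-\J_\e(U^\e\odot w+F,0),\qquad[U^\e\odot w+F,0]_\beta\le C.\]
Lemma \ref{J}(1) gives $\|w\|_{X_\beta}\le C$, and $\mathcal L_\e(g+w)=g$.

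Suppose now that $z\in X_\beta$ and $\mathcal L_\e z=0$. Then $z(t)=\Sigma_\e(t,s)z(s)$ for $0<s<t$, and $\|z(s)\|=O(s^{1/4})$ by Lemma \ref{J}(1). Proposition \ref{key} gives $\|z(t)\|=O(s^{1/8})$ as $s\to0$. Hence $z=0$.
\end{proof}

\begin{proposition}\label{exist}
There exists $T_0\in(0,T_1]$ such that, for all $0\le\e\le r_0/2$, equation \eqref{z} has a solution on $(0,T_0)$ with $\|z^\e\|_{X_{1/5}}\le C$. For $\e>0$, the field $U^\e+z^\e$ is a weak solution of \eqref{NS} in the energy class and in $L^8(0,T_0;L^4)$.
\end{proposition}

\begin{proof}
Equation \eqref{z} is equivalent to
\[z=\mathcal L_\e^{-1}\big(S_\e(\cdot)a_0-\J_\e(E^\e,f^\e)\big)-\mathcal L_\e^{-1}\J_\e(z\otimes z,0).\]
By Lemmas \ref{res}, \ref{J} and \ref{inv}, the first term is bounded in $X_{1/5}$, uniformly in $\e$ and $T$. By \eqref{prod}, the second comes from a bilinear map of norm at most $CT^{1/20}$. The contraction principle applies for some $T=T_0$ independent of $\e$.

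The solution satisfies
\begin{equation}\label{bounds}
[Q^\e(z^\e),f^\e]_{1/5}\le C,\qquad\|z^\e(t)-S_\e(t)a_0\|\le Ct^{3/10},\qquad\|z^\e(t)\|_4\le Ct^{-3/40}.
\end{equation}
In particular $Q^\e(z^\e)\in L^2_tL^2_x$ and $f^\e\in L^1_tL^2_x$. Thus $z^\e$ is the energy solution of a forced Stokes problem, and it belongs to $C([0,T_0];H_\e)\cap L^2(0,T_0;V_\e)$. The last bound in \eqref{bounds} gives $z^\e\in L^8_tL^4_x$. For fixed $\e>0$, the field $U^\e$ belongs to all these spaces as well.
\end{proof}

\section{Passing to the limit}

Define $u=U^0+z^0$ on $(0,T_0]$. It solves the Navier-Stokes equations in $\R^3$, and $u(t)\in L^2\cap L^4$ for $t>0$. As $t\to0$, we have $U^0(t)\to U_0$ in $L^1$ and $z^0(t)\to a_0$ in $L^2$. Hence $u(t)\to u_0$ in $L^1_{\rm loc}$.

By the classical local theory \cite{Ka}, $u$ extends to a maximal solution in $C((0,T^*);L^2\cap L^4)$, with $T_0<T^*\le\infty$. It is smooth for $0<t<T^*$. If $T^*$ is finite, then $\|u(t)\|_4\to\infty$ as $t\to T^*$. We can now state our main result.

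\begin{theorem}\label{main}
Let $\CC_1,\dots,\CC_N$ be disjoint smooth embedded closed curves in $\R^3$. Let $\gamma_1,\dots,\gamma_N$ be any real numbers, and let $v_0\in H^1(\R^3)$ be any divergence-free field. Let $u$ be the above solution in $\R^3$, whose initial vorticity is $\curl v_0+\sum_j\gamma_j\delta_{\CC_j}$, and let $T^*>0$ be its maximal time of regularity.

For every $T<T^*$ there exist $\e_0>0$ and $C$ such that, for $0<\e<\e_0$:
\begin{enumerate}
\item all Leray-Hopf solutions of \eqref{NS} with the data \eqref{data} coincide on $[0,T]$, and this solution $u^\e$ is smooth in $(0,T]\times\overline{\Pi_\e}$;
\item for $0<t\le T$,
\[\|u^\e(t)-u(t)\|_{L^2(\R^3)}\le C\Big(\frac1{\sqrt{|\log\e|}}+\frac\e t\Big).\]
\end{enumerate}
\end{theorem}

\begin{proof}
We first work on $(0,T_0)$, with $u^\e=U^\e+z^\e$ and $d=z^\e-z^0\in X_{1/5}\subset X_{1/4}$. Subtracting the two equations \eqref{z}, we find
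\begin{align}
\mathcal L_\e d={}&D_\e(\cdot)a_0-(\J_\e-\J_0)\big(Q^0(z^0),f^0\big)\notag\\
&-\J_\e\big((U^\e-U^0)\odot z^0+E^\e-E^0,\ f^\e-f^0\big)\label{diff}\\
&-\J_\e\big(z^\e\otimes d+d\otimes z^0,0\big).\notag
\end{align}
The first line on the right is at most $C\ell_\e$ in $X_{1/4}$, by Lemma \ref{J} and \eqref{bounds}. The second is at most $C\e^{1/20}$, by \eqref{U} and Lemma \ref{res}. The third is at most $CT_0^{1/20}\|d\|_{X_{1/4}}$, by \eqref{prod}. We may assume that $T_0$ was chosen small enough to absorb this last term. Lemma \ref{inv} then gives $\|d\|_{X_{1/4}}\le C\ell_\e$.

Insert this bound in \eqref{diff}, and use the $L^2$ estimates of Lemma \ref{J} and Proposition \ref{L5}. We obtain $\|d(t)\|\le C\ell_\e$. By \eqref{U}, $\|U^\e-U^0\|_p\le C\e/t$ for every $p$. This proves (2) on $(0,T_0]$. It also shows that, with $t_0=T_0/2$,
\begin{equation}\label{mid}
\|u^\e(t)-u(t)\|+\|u^\e(t)-u(t)\|_4\le C\ell_\e\qquad\mbox{for }t_0\le t\le T_0.
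\end{equation}

Now let $T_0<T<T^*$. We extend $u^\e$ to $[T_0,T]$ in the form $u+w$. Duhamel's formula from time $t_0$ leads to the equation
\begin{equation}\label{vol}
w(t)=g(t)-\int_{T_0}^tS_\e(t-\tau)\dv(u\odot w+w\otimes w)\,d\tau,
\end{equation}
where
\begin{align*}
g(t)={}&S_\e(t-t_0)(u^\e-u)(t_0)+D_\e(t-t_0)u(t_0)-\int_{t_0}^tD_\e(t-\tau)\dv(u\otimes u)\,d\tau\\
&-\int_{t_0}^{T_0}S_\e(t-\tau)\dv(u^\e\otimes u^\e-u\otimes u)\,d\tau.
\end{align*}
The field $u$ is bounded in $L^2\cap L^4$ on $[t_0,T]$. Hence \eqref{S}, \eqref{kap}, \eqref{mid} and Proposition \ref{D} give $\|g\|+\|g\|_4\le C\ell_\e$ on $[T_0,T]$.

By \eqref{S}, the $L^4$ norm of the integral in \eqref{vol} is at most
\[C\int_{T_0}^t(t-\tau)^{-7/8}\big(\|w\|_4+\|w\|_4^2\big)\,d\tau.\]
Use the norm $\sup_te^{-Mt}\|w(t)\|_4$, with $M$ so large that the linear part has norm at most $1/4$. For small $\e$, the contraction principle provides a solution with $\|w\|_4\le C\ell_\e$. Then \eqref{S} with $p=2$ gives $\|w\|\le C\ell_\e$.

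The extended field $u^\e$ satisfies Duhamel's formula in $\Pi_\e$, with $u^\e\otimes u^\e$ bounded in $L^2$ on $[t_0,T]$. Together with Proposition \ref{exist}, this shows that $u^\e$ is a weak solution of \eqref{NS} in the energy class and in $L^8(0,T;L^4)$. Serrin's theorem gives (1), and (2) has been proved along the way.
\end{proof}

In the axisymmetric case there is no restriction on time.

\begin{corollary}
Assume that the $\CC_j$ are circles with a common axis, and that $v_0$ is axisymmetric without swirl. Then $T^*=\infty$, so Theorem \ref{main} holds for every finite $T$.
\end{corollary}

\begin{proof}
The domain $\Pi_\e$ and the field $u_0^\e$ are invariant under rotations about the axis and under reflections in planes containing it. By uniqueness so is $u^\e$, and hence so is $u$. Thus $u(T_0)$ is axisymmetric without swirl, and it belongs to $H^2(\R^3)$. Such data give globally regular solutions, by the theorem of Ladyzhenskaya and of Ukhovskii and Yudovich; see \cite{UY,LMNP}.
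\end{proof}

\section{Conclusions}

Theorem \ref{main} says that, at fixed viscosity, a thin wire cannot hold the vortex that surrounds it. Whatever the Reynolds numbers $|\gamma_j|/\nu$, the circulation passes into the fluid and then evolves as if the wire were absent. By \eqref{bounds}, the first stage of this process is described in every cross-section by the flow around a stopped cylinder: the error is $O(t^{-3/40})$ in $L^4$, while $U^\e$ has size $t^{-1/4}$ for $t\ge\e^2$. The case $\e=0$ of our argument also gives a short proof of the existence of smooth solutions starting from a filament of arbitrary circulation, first established in \cite{BGH}. We expect the two constructions to produce the same solution, but we have not checked that $u$ lies in the uniqueness class of that paper.

Several questions are left open. The first concerns other cross-sections. The circular shape makes the planar flow $W^\e$ a solution of a linear equation. For a general shape, one would need the large-time behavior of the nonlinear planar flow, together with bounds on its pressure, and we have not treated this case.

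A second question is the size of the correction. Slender-body theory suggests that it is of order $|\log\e|^{-1}$ and is generated by a line force along $\CC$. The exponent $1/2$ in Theorem \ref{main} is therefore probably not optimal.

Finally, our constants deteriorate rapidly as $|\gamma_j|/\nu$ grows, so the theorem gives no useful information when the viscosity vanishes together with the radius. For obstacles shrinking to a point, without circulation, this joint limit was obtained in \cite{ILN09} when the obstacle is small enough relative to the viscosity. With fixed circulation around a wire, it would have to capture the motion of the released filament along its binormal.

\end{document}
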